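# Almost everywhere convergence of Fourier series beyond $L\log L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fourier series of every function in $L\log L/(\log\log L)^c$ converges almost everywhere, for an absolute $c>0$. Thus $L\log L$ is not the endpoint of the Carleson–Hunt theorem. We also prove that $S_nf=o(\log n/(\log\log n)^c)$ almost everywhere for every integrable $f$. This disproves Hardy's conjecture that his 1913 bound $o(\log n)$ is sharp. The weak-$L^p$ norm of the Carleson operator is shown to be $o(1/(p-1))$ as $p\to1$.

## 1. Introduction

Let $S_nf$ be the Fourier partial sums of $f$ on $\mathbb T=\mathbb R/\mathbb Z$, and let $S^*f=\sup_n|S_nf|$. The best previous results near $L^1$ are the following.

* **Convergence.** After Carleson [C] and Hunt [Hu], Antonov [A] proved almost everywhere convergence in $L\log L\log\log\log L$. A 2026 preprint of OpenAI [O] reaches the long-conjectured class $L\log L$.
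* **Growth.** Hardy [Ha] proved $S_nf=o(\log n)$ almost everywhere for $f\in L^1$ and conjectured that this is sharp. The bound has not been improved since; see [G, M].
* **Weak type.** Di Plinio [D] proved the weak-$L^p$ bound $O(1/(p-1))$ for the Walsh–Carleson operator. Di Plinio and Fragkos [DF] proved it for $S^*$.
* **Divergence.** Improving on Konyagin [K1], Gabdullin [G] constructed divergent series in every class $\varphi(L)$ with $\varphi(t)=o(t\sqrt{\log t})$. He also showed that no fixed sequence of order $o(\sqrt{\log n})$ bounds the growth of $S_nf$ for all $f\in L^1$.

The three upper bounds reflect one estimate: a function of height $e^M$ with bounded local averages has partial sums of size $O(M)$. We improve this estimate. Write $f^*$ for the uncentred Hardy–Littlewood maximal function, and put
$$V(M)=M(\log M)^{-1/240}.$$

**Theorem A.** If $M\ge3$, $|f|\le e^M$ on $\mathbb T$ and $2\le q<\infty$, then
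$$\int_{\{f^*\le1\}}(S^*f)^q\lesssim_q V(M)^q\,\|f\|_1 .$$

**Theorem B.** Fix $0<c<1/240$.

1. Let $\Psi(t)=t\log(e+t)/(\log\log(e^e+t))^c$. Then $|\{S^*f>1\}|\lesssim_c\int\Psi(|f|)$. If this integral is finite, $S_nf\to f$ almost everywhere.
2. For every $f\in L^1(\mathbb T)$, almost everywhere,
$$S_nf=o\big(\log n/(\log\log n)^c\big).$$
3. For $1<p\le2$,
$$\|S^*\|_{L^p\to L^{p,\infty}}\lesssim_c\frac1{p-1}\Big(\log\Big(e+\frac1{p-1}\Big)\Big)^{-c}.$$
4. If the $L^1$ modulus of continuity of $f$ satisfies $\sum_{n\ge16}\frac{\omega_1(f,1/n)}{n(\log\log n)^c}<\infty$, then $S_nf\to f$ almost everywhere.

Part 4 answers Zygmund's question whether the condition $\sum\omega_1(f,1/n)/n<\infty$ can be weakened (see [M]). The exponent $1/240$ is not optimized. We do not lower the power of the main logarithm, and Konyagin's conjecture $S_nf=o(\sqrt{\log n})$ [K2] remains open.

**Method.** We bound the number of jumps of the dyadic martingales of the modulations of $f$, uniformly in the frequency. Time is cut into roughly $M$ stages, which are grouped into windows of $T$ stages.

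A variational problem splits $f$ into pieces whose masses barely change in a typical window. On each piece, the relevant characters lie near a subspace of dimension roughly $e^T$. We do this for many values of $T$ at once. For most $T$, a relevant character already lies near a much smaller subspace. Since the characters form a group, maximality then shows that such characters are covered by few translates of one measure of small entropy cost. They therefore make far fewer than $T$ jumps in the window.

The variational problem is a change of density in the spirit of Lewis [L]. The passage from jumps to Fourier sums uses Petermichl's averaging [P], an adapted form of Chang's lemma [Ch], and the subgaussian inequality of [CWW]. The same dyadic model, signed spans of frequencies, and entropy methods also appear in [O]. We use no result of [O].

**Conventions.** Put $e(t)=e^{2\pi it}$ and $e_\xi(y)=e(\xi y)$. The constant $C$ and implied constants are absolute unless indicated.

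A *tree* is a finite family of dyadic intervals (*nodes*) with a root, in which each node is a leaf or has both halves as children. A random path chooses each child with probability $1/2$. Its filtration is $\mathcal F_k$, and all processes stop at the leaf.

For a process $X$, let $N_\delta(X;[k,k'])$ be the largest number of nonoverlapping intervals $[s,t]\subset[k,k']$ with $|X(t)-X(s)|\ge\delta$. If time is cut into consecutive pieces, $N_\delta$ is at most the sum of $1+N_\delta$ over the pieces.

We use Garsia's inequality [Ga]. If $A_k$ is adapted and nondecreasing, with $A_0=0$, then
$$\mathbb E[A_\infty-A_{k-1}\mid\mathcal F_k]\le b\ \text{ for all }k\quad\Longrightarrow\quad \mathbb E e^{A_\infty/2b}\le2.\tag{1.1}$$
Apply this to the number of successive displacements of size $\delta/2$ of a Hilbert-valued martingale $X$ with $|X|\le1$. For $\delta\le1$ it gives
$$\mathbb E\exp(\delta^2N_\delta(X)/C)\le2.\tag{1.2}$$

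## 2. The entropy of a family of characters

We write $H$ for Shannon entropy, $\mathbf I$ for mutual information, and $D(\rho\|\rho')=\operatorname{tr}\rho(\log\rho-\log\rho')$. We use the following standard facts [W]:

* concavity and subadditivity of the von Neumann entropy $-\operatorname{tr}\rho\log\rho$;
* the data processing inequality;
* Pinsker's inequality $\|\rho-\rho'\|_1^2\le2D(\rho\|\rho')$ for density matrices;
* the Powers–Størmer inequality $\|\rho^{1/2}-\rho'^{1/2}\|_{HS}^2\le\|\rho-\rho'\|_1$ for positive matrices.

Let $a\mapsto\chi_a$ be a homomorphism from an abelian group $\Gamma$ to the unimodular functions on a finite set $Y$. For finitely supported probabilities $\omega$ on $\Gamma$ and $\nu$ on $Y$, define
$$\psi_y(w)=\sqrt{\omega(w)}\,\overline{\chi_w(y)},\qquad \sigma(\omega,\nu)=\int\psi_y\psi_y^*\,d\nu(y).$$
Let $S(\omega,\nu)$ be the von Neumann entropy of $\sigma(\omega,\nu)$. This matrix has the same nonzero spectrum as $\rho_\omega=\sum_w\omega(w)\chi_w\chi_w^*$ acting on $L^2(\nu)$.

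**(E1)** $0\le S(\omega*\mu,\nu)-S(\omega,\nu)\le\min\{S(\mu,\nu),\,H(\omega*\mu)-H(\omega)\}$.

Indeed, $\rho_{\omega*\mu}$ is a $\mu$-average of unitary conjugates of $\rho_\omega$. The difference is the mean relative entropy of these conjugates from their average. By data processing it is at most $\mathbf I(a;a+w)=H(\omega*\mu)-H(\omega)$, where $a\sim\mu$ and $w\sim\omega$ are independent. The other bound is subadditivity, since $\psi_y^{\omega*\mu}$ and $\psi_y^\omega\otimes\psi_y^\mu$ have the same Gram matrix.

**(E2)** Let $z$ be jointly distributed with $y\sim\nu$, and let $\nu^z$ be the conditional law of $y$. The *Holevo quantity* of $z$ is
$$S(\omega,\nu)-\mathbb E S(\omega,\nu^z)=\mathbb E D\big(\sigma(\omega,\nu^z)\,\|\,\sigma(\omega,\nu)\big).$$
By data processing it lies in $[0,\mathbf I(z;y)]$. By concavity it does not increase when $z$ is replaced by a function of $z$.

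**(E3)** Let $\mu$ be uniform on $N$ elements and let $E\subset L^2(\nu)$ have dimension at most $e^s$, where $s\ge0$. Then
$$S(\mu,\nu)\le s+\log2+\log N\sum_a\mu(a)\operatorname{dist}(\chi_a,E)^2.$$
To see this, delete the off-diagonal blocks of $\rho_\mu$ relative to $E\oplus E^\perp$. This does not decrease entropy, and the second block has rank at most $N$.

For the rest of this section let $Q$ be a power of two, $Y=\{0,1/Q,\dots,1-1/Q\}$ and $\Gamma=\mathbb Z/Q$, with characters $e_\xi$. Taking $\mu$ uniform on $\Gamma$ in (E1) gives
$$H(\omega)-S(\omega,\nu)\le\log Q-H(\nu).\tag{2.1}$$

For a dyadic interval $J$ of length $1/n\ge1/Q$, let $\gamma_J$ be uniform on $\{0,\dots,n-1\}$. Measure $\psi_y^{\gamma_J}$ in the Fourier basis of $\mathbb C^n$. The outcome $z\in\mathbb Z/n$ has probability $O((1+\operatorname{dist}(z-ny,n\mathbb Z))^{-2})$, so $z-\lfloor ny\rfloor$ has bounded entropy. In particular,
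$$S(\gamma_J,\nu)\le C\quad\text{if $\nu$ is supported in }J.\tag{2.2}$$

**Lemma 2.1 (change of scale).** Let $y\sim\nu$ lie in a dyadic interval $I$. Partition $I$ into dyadic intervals of length at least $1/Q$, and let $J$ be the one containing $y$. Let $h$ be the Holevo quantity of $J$, and put $K=\mathbb E\log(\nu(J)|I|/|J|)$. Then
$$H(\omega)+\log|I|\le\mathbb E\big[H(\omega*\gamma_J)+\log|J|\big]+2h+2K+C.$$

*Proof.* Call $H(\omega)+\log|I|-H(\omega*\gamma_J)-\log|J|$ the loss of $J$. It depends only on $|J|$.

Suppose first that all lengths are equal, and write $\gamma=\gamma_J$. The conditional entropy of $J$ given the state $\psi_y^\omega\otimes\psi_y^\gamma$ equals
$$H(J)+\mathbb ES(\omega*\gamma,\nu^J)-S(\omega*\gamma,\nu).$$
By data processing it is at most $H(J\mid z)\le C$. Now (E1) gives $H(J)-h\le H(\omega*\gamma)-H(\omega)+C$. Since $H(J)=\log(|I|/|J|)-K$, the loss is at most $h+K+C$.

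In general, let $\kappa$ be the positive part of the loss, rounded up to an integer. Let $h_\kappa,K_\kappa\ge0$ be the quantities $h,K$ for the conditional law $\nu^\kappa$. Apply the first case to $\nu^\kappa$, using the largest length that has this value of $\kappa$. Coarsening the partition increases neither $h_\kappa$ nor $K_\kappa$, so $\kappa\le h_\kappa+K_\kappa+C$.

Finally, $\mathbb Eh_\kappa\le h$, $\mathbb EK_\kappa=K+H(\kappa)$, and $H(\kappa)\le\frac12\mathbb E\kappa+C$. Hence $\mathbb E\kappa\le2h+2K+C$. ∎

## 3. Entropy controls jumps

Return to general $\Gamma$ and $\chi_a$. Suppose each leaf $J$ of a tree carries a number $\alpha_J\in[0,1]$, a probability $\nu_J$ on $Y$, and a function $|g_J|\le1$. Put
$$X_a(k)=\mathbb E\Big[\alpha_J\int g_J\chi_a\,d\nu_J\,\Big|\,\mathcal F_k\Big].$$

**Lemma 3.1.** Suppose $\mathbb E\,\alpha_JD(\sigma(\omega,\nu_J)\|\rho)\le h$ for some density matrix $\rho$. Let $P:\Gamma\to[0,\infty)$ satisfy $\sum P\le e^s$, where $s\ge0$, and put
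$$B=\Big\{a:\sum_w\min(\omega(w),P(a+w))\ge\tfrac12\Big\}.$$
For $0<\delta\le1$ there are stopping times $0=\tau_0\le\tau_1\le\cdots$ with the following properties.

1. The first index $n_*$ at which $\tau_i$ is at a leaf satisfies $\mathbb En_*\lesssim\delta^{-4}(1+h)$.
2. $\mathbb E\sup_{a\in B}N_\delta(X_a)\lesssim\delta^{-7}(1+h+s)$.
3. For $n\ge1$ and $0<\varepsilon\le1/2$, with $\mathcal S$ ranging over subsets of $\{0,\dots,n-1\}$ of size at most $\varepsilon n$,
$$\mathbb E\sup_{a\in B,\,\mathcal S}\ \sum_{i\in\mathcal S}\big(1+N_\delta(X_a;[\tau_i,\tau_{i+1}])\big)\lesssim\delta^{-3}\big(1+s+n\varepsilon\log(1/\varepsilon)\big).$$

*Proof.* Put $\sigma_k=\mathbb E[\alpha_J\sigma(\omega,\nu_J)\mid\mathcal F_k]$. Given $\tau_i$, let $\tau_i'\ge\tau_i$ be the first time at which the current node is a leaf or has a child where $\|\sigma-\sigma_{\tau_i}\|_1>\delta^2/64$. Set $\tau_{i+1}=\tau_i'$ in the first case and $\tau_{i+1}=\tau_i'+1$ in the second.

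The density matrices $\hat\sigma_k=\sigma_k\oplus(1-\operatorname{tr}\sigma_k)$ form a martingale. Therefore
$$\sum_i\mathbb ED(\hat\sigma_{\tau_{i+1}}\|\hat\sigma_{\tau_i})=\mathbb ED(\hat\sigma_\infty\|\hat\sigma_0)\le\mathbb ED\big(\hat\sigma_\infty\,\|\,\tfrac12(\rho\oplus1)\big)\le h+\log2.$$
In the second case a deviating child is chosen with probability at least $1/2$. Pinsker's inequality proves part 1.

For $u\in\Gamma$, consider the vector $\mathbb E[\alpha_J\int g_J\chi_u\psi_y\,d\nu_J\mid\mathcal F_{\tau_i'}]$. Its $w$-th coordinate is $\sqrt{\omega(w)}X_{u-w}(\tau_i')$. By Cauchy–Schwarz, its inner product with any vector $z$ has modulus at most $|\sigma_{\tau_i'}^{1/2}z|$. So it equals $\sigma_{\tau_i'}^{1/2}v_u$ for some $\mathcal F_{\tau_i'}$-measurable vector with $|v_u|\le1$.

For $\tau_i\le k\le\tau_i'$ put $v_u(k)=\mathbb E[v_u\mid\mathcal F_k]$. The vectors $z_w=\omega(w)^{-1/2}\sigma_{\tau_i}^{1/2}\mathbf 1_w$ have norm at most $1$. For every $a$ and every probability $\omega'\le2\omega$, Cauchy–Schwarz and Powers–Størmer give
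$$\Big|X_a(k)-\sum_w\omega'(w)\langle v_{a+w}(k),z_w\rangle\Big|\le2\,\mathbb E\big[\|\sigma_{\tau_i'}^{1/2}-\sigma_{\tau_i}^{1/2}\|_{HS}\mid\mathcal F_k\big]\le\delta/4.$$
Thus a $\delta$-jump of $X_a$ inside $[\tau_i,\tau_i']$ is a $\delta/4$-jump of $v_{a+w}$ for a set of $w$ of $\omega'$-measure at least $\delta/8$.

Put $Z_{u,i}=\delta^2N_{\delta/4}(v_u;[\tau_i,\tau_i'])/C$. By (1.2), $\mathbb E[e^{Z_{u,i}-1}\mid\mathcal F_{\tau_i}]\le1$. We have shown that
$$N_\delta(X_a;[\tau_i,\tau_{i+1}])\le1+C\delta^{-3}\sum_w\omega'(w)Z_{a+w,i}.$$

For $a\in B$ take $\omega'$ proportional to $\min(\omega,P(a+\cdot))$. Then $\omega'\le2\omega$ and $\omega'\le2P(a+\cdot)$. For any finite index set $\mathcal S$, Jensen's inequality gives
$$\sum_w\omega'(w)\sum_{i\in\mathcal S}Z_{a+w,i}\le|\mathcal S|+\log\Big(2\sum_uP(u)\exp\sum_{i\in\mathcal S}(Z_{u,i}-1)\Big).$$
The argument of the logarithm does not depend on $a$. Its mean is at most $2e^s$, both for deterministic $\mathcal S$ and for $\mathcal S=\{i<n_*\}$. The latter choice proves part 2. For part 3, sum the argument of the logarithm over the at most $\exp(Cn\varepsilon\log(1/\varepsilon))$ admissible sets. ∎

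## 4. The jump theorem and the structure of one window

Let $Y=\{0,1/Q,\dots,1-1/Q\}$, with $Q$ a power of two. Take a tree with root $I_0\subset[0,1)$ and nodes of length at least $1/Q$. Let $d$ be a large integer, and let $\nu$ be a probability on $Y\cap I_0$ such that
$$\nu(I)=|I|/|I_0|\ \text{ for every node }I,\qquad \nu(\{y\})\le e^d/(Q|I_0|).$$
A point $y\sim\nu$ then determines the random path. Write $\nu_I$ for its law given $y\in I$.

For $1\le i\le d$, let $b_i$ be a stopping time and let $\lambda_i$ be an $\mathcal F_{b_i}$-measurable integer. Fix $|g|\le1$. For $a\in\mathbb Z^d$ define
$$\chi_a(y)=e\Big(y\sum_ia_i\lambda_i(y)\Big),\qquad X_a(k)=\mathbb E[g\chi_a\mid\mathcal F_k],\qquad b(a)=\max_{a_i\ne0}b_i,$$
with $b(0)=0$. Put $\mathcal A=\{-1,0,1\}^d$ and $L=\log d$.

**Theorem 4.1.** Let $d$ be sufficiently large and $L^{-1/10}\le\delta\le1$. With probability at least $0.9$,
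$$\max_{a\in\mathcal A}N_{30\delta}(X_a;[b(a),\infty))\lesssim\delta^{-8}\,d\,L^{-1/4}.$$

The proof occupies this section and the next. In this section fix $d^{2/3}\le T\le d^{3/4}$ and put
$$m=L^{1/4},\qquad A=TL^2,\qquad p=TL^3,\qquad p'=p/(p-1).$$

### The variational problem

Let $G=(\mathbb Z/d^3)^d$, so that $\log|G|=3dL$. For $v\in G$ put
$$\tilde\chi_v(y)=e\Big(d^{-3}\sum_iv_i\lfloor d^3\lambda_i(y)y\rfloor\Big).$$
Then $|\chi_a-\tilde\chi_a|\le2\pi d^{-2}$ for $a\in\mathcal A$. For $c\in\mathbb C^G$ write $\varphi_c=\sum_vc_v\tilde\chi_v$.

For a node $I$, let $\mathcal W_I$ consist of the weights
$$W(y)=\exp\Big\{A^{-1}\big(H(\omega)+\log|I|+m\langle(\log\rho)\psi_y,\psi_y\rangle\big)\Big\}.$$
Here $\omega$ is a probability on $\mathbb Z/Q$, the vector $\psi_y$ is formed from $\omega$ and the characters $e_\xi$, and $\rho$ is a density matrix. The value $W(y)=0$ is allowed. For any probability $\nu'$,
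$$A\int\log W\,d\nu'\le H(\omega)+\log|I|-mS(\omega,\nu'),\tag{4.1}$$
with equality when $\rho=\sigma(\omega,\nu')$.

Define
$$\Lambda(I)=\max\int\log\Phi\,d\nu_I,\qquad \Phi=\sum_\ell q_\ell|\varphi_\ell|^2W_\ell.$$
The maximum is over finite convex combinations with $W_\ell\in\mathcal W_I$ and $\varphi_\ell=\varphi_{c^\ell}$, $\|c^\ell\|_{p'}\le1$. It is attained: $|Y|+1$ terms suffice, the parameters range over a compact set, and the objective is upper semicontinuous.

Fix a maximizer $\Phi_I$ with all $q_\ell>0$. Differentiating towards any admissible function gives
$$\int\frac{|\varphi_c|^2W}{\Phi_I}\,d\nu_I\le\|c\|_{p'}^2\qquad(c\in\mathbb C^G,\ W\in\mathcal W_I).\tag{4.2}$$
For the pairs $(\varphi_\ell,W_\ell)$ these integrals have $q$-average $1$, so each equals $1$.

Attach to $y\sim\nu_I$ a random *label* by
$$\Pr(\ell\mid y)=q_\ell|\varphi_\ell(y)|^2W_\ell(y)/\Phi_I(y).$$
Then $\Pr(\ell)=q_\ell$. Let $\nu^\ell$ be the law of $y$ given $\ell$, and let $\omega_\ell$ be the probability defining $W_\ell$. In the rest of this section all probabilities are conditional on $y\in I$, and $\mathbf 1_\ell$ indicates that the label is $\ell$.

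**Lemma 4.2.**

1. $-Cm/A\le\Lambda(I)\le7d/A$, and $\mathbf I(\ell;y)\lesssim d/A$.
2. $\|\varphi_c/\varphi_\ell\|_{L^2(\nu^\ell)}\le\|c\|_{p'}$ for all $c$. In particular $\|c^\ell\|_{p'}=1$.
3. $H(\omega_\ell*\mu)-H(\omega_\ell)\le mS(\mu,\nu^\ell)$ for every probability $\mu$ on $\mathbb Z/Q$.

*Proof.* For the lower bound in part 1, take $\varphi=1$ and $\omega=\gamma_I$, and use (2.2).

For the upper bounds, note that
$$\Lambda(I)=\mathbb E\log(|\varphi_\ell|^2W_\ell)-\mathbf I(\ell;y).$$
Since $|\varphi_\ell|\le|G|^{1/p}$, we have $\log|\varphi_\ell|^2\le6d/A$. By (4.1), (2.1) and the bound on $\nu$,
$$A\,\mathbb E\log W_\ell\le\log(Q|I|)-H(y\mid\ell)\le d+\mathbf I(\ell;y).$$
Hence $\Lambda(I)+(1-1/A)\mathbf I(\ell;y)\le7d/A$, which proves part 1.

Part 2 is (4.2) with $W=W_\ell$.

Taking $c=c^\ell$ in (4.2) gives $\int(W/W_\ell)\,d\nu^\ell\le1$ for all $W\in\mathcal W_I$. By Jensen's inequality and (4.1), $\omega_\ell$ maximizes $H(\omega)-mS(\omega,\nu^\ell)$. Compare it with $\omega_\ell*\mu$ and use (E1) to obtain part 3. ∎

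### Stability in a window

A *window* starting at $I$ is the subtree between $I$ and a partition of $I$ into nodes. Let $J$ be the member of this partition containing $y$. Let $h_\ell$ be the Holevo quantity of $J$ for $(\omega_\ell,\nu^\ell)$.

**Lemma 4.3.** There is an event $\mathcal G$, determined by $(y,\ell)$, such that
$$A\Pr(\mathcal G^c)+m\sum_\ell q_\ell h_\ell\lesssim A\big(\mathbb E\Lambda(J)-\Lambda(I)\big)+Cm.\tag{4.3}$$
On $\mathcal G$ we have $\Pr(\ell\mid J)\le4q_\ell$. For all $\ell$ and $c$,
$$\mathbb E\big[\mathbf 1_{\mathcal G}\mathbf 1_\ell|\varphi_c/\varphi_\ell|^2\mid J\big]\le2q_\ell\|c\|_{p'}^2.\tag{4.4}$$

*Proof.* Let $W_\ell^J\in\mathcal W_J$ be the weight with $\omega=\omega_\ell*\gamma_J$ and $\rho=\sigma(\omega,\nu^{\ell,J})$. Put
$$U=\frac{W_\ell^J\,\Phi_I}{W_\ell\,\Phi_J},\qquad \Delta=-\mathbb E\log U.$$
By (4.2) at $J$,
$$\mathbb E\big[\mathbf 1_\ell\,U\,|\varphi_c/\varphi_\ell|^2\mid J\big]\le q_\ell\|c\|_{p'}^2.\tag{4.5}$$
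Taking $c=c^\ell$ gives $\mathbb E[U\mid\ell,J]\le q_\ell/\Pr(\ell\mid J)$. Consequently $\mathbb EU\le1$, and $\Delta\ge\mathbf I(\ell;J)$ by Jensen's inequality.

Apply Lemma 2.1 to each $\nu^\ell$. Since $\nu_I(J)=|J|/|I|$, the quantities $K$ have $q$-average $\mathbf I(\ell;J)$. Together with (4.1), (E1) and (2.2), this gives
$$A\,\mathbb E\log(W_\ell^J/W_\ell)\ge(m-2)\sum_\ell q_\ell h_\ell-2\mathbf I(\ell;J)-Cm.$$
Also $\Delta=\mathbb E\Lambda(J)-\Lambda(I)-\mathbb E\log(W_\ell^J/W_\ell)$. Hence
$$(A-2)\Delta+(m-2)\sum_\ell q_\ell h_\ell\le A\big(\mathbb E\Lambda(J)-\Lambda(I)\big)+Cm.$$

Let $\mathcal G=\{U\ge1/2,\ \Pr(\ell\mid J)\le4q_\ell\}$. Then (4.5) gives (4.4). It also shows that $\Pr(U<1/2\mid\ell,J)\ge1/2$ whenever $\Pr(\ell\mid J)>4q_\ell$. Therefore
$$\Pr(\mathcal G^c)\le3\Pr(U<1/2)\lesssim\mathbb E(U-1-\log U)\le\Delta,$$
and (4.3) follows. ∎

For times $k$ in the window define
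$$X_a^\ell(k)=q_\ell^{-1}\mathbb E[\mathbf 1_{\mathcal G}\mathbf 1_\ell\,g\chi_a\mid\mathcal F_k].$$
Then
$$|X_a^\ell|\le2,\qquad \Big|X_a(k)-\sum_\ell q_\ell X_a^\ell(k)\Big|\le\Pr(\mathcal G^c\mid\mathcal F_k).\tag{4.6}$$

### The relevant characters lie near a small subspace

**Lemma 4.4.** For each label there are a set $\mathcal C_\ell\subset\mathcal A$ and a space $E_\ell$ of functions on $Y$, of dimension at most $\exp(TL^4)$, such that:

1. If $a\in\mathcal C_\ell$, then $\operatorname{dist}_{L^2(\nu^\ell)}(\chi_a,E_\ell)^2\le d^{-1/2}$.
2. For each $a\in\mathcal A$, with probability at least $1-e^{-p/2}$,
$$\sum_{\ell:\,a\notin\mathcal C_\ell}q_\ell\max_k|X_a^\ell(k)|\le6\delta.\tag{4.7}$$

*Proof.* Fix $\ell$, write $c=c^\ell$, and let $\pi(w)=|c_w|^{p'}$. This is a probability on $G$. Put
$$Z_v(k)=q_\ell^{-1}\mathbb E[\mathbf 1_{\mathcal G}\mathbf 1_\ell\,g\tilde\chi_v/\varphi_\ell\mid\mathcal F_k].$$
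By (4.4), Cauchy–Schwarz and duality, $\|Z(k)\|_{\ell^p(G)}\le2$. Moreover,
$$X_a^\ell(k)=\sum_wc_wZ_{a+w}(k)+O(d^{-2}).$$
Let $P(v)=(e/\delta)^p\,\mathbb E\max_k|Z_v(k)|^p$. Doob's inequality gives $\sum P\le(12/\delta)^p$. Define
$$\Omega_a=\{w:\pi(w)\le P(a+w)\},\qquad \mathcal C_\ell=\{a\in\mathcal A:\pi(\Omega_a)\ge\delta\}.$$
We will use the inequality $x^{1/p'}\le x+1/p$ for $0\le x\le1$.

*Part 2.* Let $\Omega_a'$ be the random set of $w\notin\Omega_a$ with $\max_k|Z_{a+w}(k)|>\delta\pi(w)^{1/p}$. Markov's inequality gives $\mathbb E\pi(\Omega_a')\le e^{-p}$. If $a\notin\mathcal C_\ell$, Hölder's inequality on $\Omega_a\cup\Omega_a'$ gives
$$|X_a^\ell(k)|\le\delta+2\big(\delta+\pi(\Omega_a')+1/p\big)+O(d^{-2}).$$
The $q$-average of $\pi(\Omega_a')$ over the labels is at most $\delta$, except with probability $e^{-p}/\delta\le e^{-p/2}$. This proves (4.7).

*Part 1.* Let $x=\pi(\Omega_a)\ge\delta$ and $\theta=\varphi_{c\mathbf 1_{\Omega_a}}/\varphi_\ell$. In $L^2(\nu^\ell)$, Lemma 4.2(2) gives $\|\theta\|\le x+1/p$ and $\|1-\theta\|\le1-x+1/p$. Hence
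$$\|\theta-x\|^2=(1-x)\|\theta\|^2+x\|1-\theta\|^2-x(1-x)\le2/p.$$

Put $t=\sum_vP(v)^{1/p'}\le(12/\delta)^p|G|^{1/p}$. The operator
$$z\longmapsto\sum_vz_vP(v)^{1/(2p')}\,\tilde\chi_v/\varphi_\ell$$
from $\ell^2(G)$ to $L^2(\nu^\ell)$ has Hilbert–Schmidt norm at most $\sqrt t$. By the definition of $\Omega_a$, it maps some vector of norm at most $\sqrt t$ to $\tilde\chi_a\theta$.

Let $E_\ell$ be spanned by its first $\lceil pt^2\rceil$ left singular vectors, or by all of them if there are fewer. This space does not depend on $a$, and its dimension is at most $\exp(TL^4)$ for large $d$. The distance from $\tilde\chi_a\theta$ to $E_\ell$ is at most $p^{-1/2}$. Dividing by $x$, we obtain
$$\operatorname{dist}(\chi_a,E_\ell)\lesssim\delta^{-1}p^{-1/2}+d^{-2},$$
which proves part 1. ∎

## 5. Proof of the jump theorem

**Step 1: a clock.** Let $v=\lceil L\rceil$. Apply Lemma 3.1 on the whole tree, with $\Gamma=\mathbb Z^d$, $\alpha_J=1$, $\omega$ uniform on $\{1,\dots,v\}^d$, and $P=v^{-d}\mathbf 1_{\{0,\dots,v+1\}^d}$. Then $\mathcal A\subset B$, and we may take $h=d\log v$ and $s=2d/v$. Call the resulting intervals $[\tau_i,\tau_{i+1}]$ *stages*.

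Put $n=\lceil C\delta^{-4}d\log L\rceil$, so that $d\le n\le dL^{1/2}$. With probability at least $0.96$, the time $\tau_n$ is at a leaf and
$$\sum_{i\in\mathcal S}\big(1+N_\delta(X_a;[\tau_i,\tau_{i+1}])\big)\lesssim\delta^{-7}dL^{-1/4}\tag{5.1}$$
for all $a\in\mathcal A$ and all $\mathcal S\subset\{0,\dots,n-1\}$ with $|\mathcal S|\le nL^{-1/2}$.

**Step 2: many window lengths.** Put $R=\lceil L^{9/10}\rceil$ and
$$T_r=\lceil d^{2/3}\rceil\lceil L\rceil^{10r}\qquad(0\le r\le R).$$
All $T_r$ lie in $[d^{2/3},d^{3/4}]$. For $1\le r\le R$ and $0\le j<n$, apply Section 4 with $T=T_r$ to the window $[\tau_j,\tau_{j+T_r}]$. We call this window $(r,j)$.

Fix $j$ and the node $I$ occupied at time $\tau_j$. Draw the labels $\ell_1,\dots,\ell_R$ for the $R$ lengths independently given $y$. Write $\mathcal C_{r,\ell}$ and $E_{r,\ell}$ for the objects of Lemma 4.4.

Define a function $F_{r,a}$, depending on $\ell_1,\dots,\ell_{r-1}$, as follows. If $a\in\mathcal C_{r',\ell_{r'}}$ for some $r'<r$, take the least such $r'$, and let $F_{r,a}\in E_{r',\ell_{r'}}$ be the approximant to $\chi_a$ from Lemma 4.4. Otherwise let $F_{r,a}=0$. Put
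$$B_{r,\ell}=\Big\{a\in\mathcal A:\ b(a)\le\tau_j,\ \ \mathbb E\big[|\chi_a-F_{r,a}|^2\mid\ell_r=\ell\big]\le\frac1{4m}\Big\}.$$
By Lemma 4.4(1),
$$\mathbb E\big[|\chi_a-F_{r,a}|^2\,\mathbf 1_{\{a\in\mathcal C_{r,\ell_r}\}}\big]\le\Pr\big(r\text{ is the least index with }a\in\mathcal C_{r,\ell_r}\big)+Rd^{-1/2}.$$
The events on the right are disjoint as $r$ varies. So whenever $b(a)\le\tau_j$,
$$\sum_{r=1}^R\Pr\big(a\in\mathcal C_{r,\ell_r}\setminus B_{r,\ell_r}\big)\le8m.\tag{5.2}$$

**Step 3: covering by translates.** Fix $r$ and a label $\ell$ for that length. For $a\in B_{r,\ell}$ we have $\chi_a=e_{\xi(a)}$ on $I$, where $\xi(a)=\sum_ia_i\lambda_i\in\mathbb Z/Q$.

Choose frequencies $\xi_1,\dots,\xi_N$ among these greedily, maintaining $P=\max_i\omega_\ell(\cdot-\xi_i)$. Start with $P=0$, and add a frequency whenever it increases $\sum P$ by more than $1/2$. At the end, $N/2\le\sum P\le N$ and
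$$\sum_w\min\big(\omega_\ell(w),P(\xi(a)+w)\big)\ge\tfrac12\qquad(a\in B_{r,\ell}).$$

Suppose $N\ge1$, and let $\mu$ be uniform on the chosen frequencies. For independent $\xi\sim\mu$ and $w\sim\omega_\ell$, the best guess of $\xi$ from $\xi+w$ succeeds with probability $\sum P/N\ge1/2$. Fano's inequality and Lemma 4.2(3) give
$$\tfrac12\log N-\log2\le H(\omega_\ell*\mu)-H(\omega_\ell)\le mS(\mu,\nu^\ell).$$

Put $i_\ell=\mathbf I(\ell_1,\dots,\ell_{r-1};y\mid\ell_r=\ell)$. Condition on the earlier labels using (E2), and apply (E3) with the space $\sum_{r'<r}E_{r',\ell_{r'}}$. By the definition of $B_{r,\ell}$,
$$S(\mu,\nu^\ell)\le i_\ell+T_{r-1}L^4+\log(2R)+\frac{\log N}{4m}.$$
Hence $s_\ell:=\log\max(N,1)\lesssim m(i_\ell+T_{r-1}L^4)$.

The labels are independent given $y$, so Lemma 4.2(1) gives
$$\sum_\ell q_\ell i_\ell\le\sum_{r'<r}\mathbf I(\ell_{r'};y)\lesssim Rd^{1/3}.$$
It follows that $\sum_\ell q_\ell s_\ell\lesssim T_r/L$.

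Apply Lemma 3.1(2) on the window, with $\Gamma=\mathbb Z/Q$, $\omega=\omega_\ell$, the measures $\nu^{\ell,J}$, and $g_J=g\mathbf 1_{\mathcal G}$. Take $\alpha_J=\Pr(\ell\mid J)/(4q_\ell)$ when this is at most $1$, and $\alpha_J=0$ otherwise. The martingale at frequency $\xi(a)$ is $X_a^\ell/4$, and the entropy hypothesis holds with $h=h_\ell$. Thus the random variable
$$\Theta_{r,j}=\delta^{-1}\sum_\ell q_\ell\sup_{a\in B_{r,\ell}}N_{4\delta}(X_a^\ell)$$
satisfies
$$\mathbb E[\Theta_{r,j}\mid\mathcal F_{\tau_j}]\lesssim\delta^{-8}\Big(\sum_\ell q_\ell h_\ell+T_r/L\Big).\tag{5.3}$$

**Step 4: good windows.** Call window $(r,j)$:

* *unstable* if $\Pr(\mathcal G^c\mid\mathcal F_k)>\delta$ at some time in it;
* *exceptional for $a$* if (4.7) fails;
* *transitional for $a$* if $b(a)\le\tau_j$ and the $r$-th term of (5.2) exceeds $\delta$.

Call it *good for $a$* if $b(a)\le\tau_j$ and none of these holds. In a good window, (4.6) and (4.7) give
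$$\Big|X_a-\sum_{\ell:\,a\in B_{r,\ell}}q_\ell X_a^\ell\Big|\le\delta+6\delta+2\delta=9\delta.$$
A $30\delta$-jump of $X_a$ is therefore a $4\delta$-jump of $X_a^\ell$ for a set of these labels of $q$-measure at least $2\delta$. So $X_a$ has at most $\Theta_{r,j}$ jumps of size $30\delta$ in a good window.

**Step 5: summation.** For $0\le s<T_r$, consider the consecutive windows $(r,j)$ with $j\equiv s\pmod{T_r}$. There are $O(n/T_r)$ of them. Inequality (4.3) telescopes in expectation. By Lemma 4.2(1),
$$\mathbb E\sum_j\Big(T_rL^2\Pr(\mathcal G^c\mid\mathcal F_{\tau_j})+m\sum_\ell q_\ell h_\ell\Big)\lesssim d+mn/T_r\lesssim d.$$
Together with (5.3), this yields
$$\mathbb E\sum_j(1+\Theta_{r,j})\lesssim\delta^{-8}(d/m+n/L)\lesssim\delta^{-8}dL^{-1/4}.$$
By Doob's maximal inequality, the expected number of stages in unstable windows is $O(d/(\delta L^2))$.

Average over $r$ uniformly, and then over $s$ uniformly. With probability at least $0.96$, the averages of $\sum_j(1+\Theta_{r,j})$ and of the number of stages in unstable windows obey these two bounds, with larger constants.

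By (5.2), for given $a$ and $j$ at most $8m/\delta$ values of $r$ are transitional. So on every path, and for every $a$, the average number of stages in transitional windows is at most
$$8nm/(\delta R)\le8nL^{-11/20}.$$

For fixed $(a,r,s)$, each successive window is exceptional with conditional probability at most $e^{-p/2}$, where $p=T_rL^3$. The probability that at least $4dL/p$ of them are exceptional is at most $2^{dL}e^{-2dL}$. There are at most $3^dd$ triples $(a,r,s)$. Hence, with probability $1-o(1)$, the exceptional windows contain at most $4d/L^2$ stages for every triple.

Take a path on which these events and that of Step 1 all hold. Such paths have probability at least $0.9$. Given $a$, choose $(r,s)$ so that each of the three averaged quantities is at most four times its average.

Cover $[b(a),\tau_n]$ by good windows and by single stages. The single stages come from the three kinds of bad window, from the first $s$ stages, and from at most one window straddling $b(a)$. For large $d$ there are at most $nL^{-1/2}$ of them, so (5.1) bounds their contribution. The good windows contribute at most $\sum_j(1+\Theta_{r,j})$. This proves Theorem 4.1. ∎

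## 6. The dyadic model

Let $0\le f\le e^M$ on $[0,1)$. Take a tree with root $[0,1)$ such that $f$ has average at most $1$ on the root and on every non-leaf node. Its averages on the leaves are then at most $2$. With $r_i$ the Rademacher functions, put
$$f_\xi(k)=\mathbb E[fe_\xi\mid\mathcal F_k],\qquad \mathcal T=\sup_{\xi\in\mathbb R}\max_k\Big|\sum_{i<k}r_{i+2}\big(f_\xi(i+1)-f_\xi(i)\big)\Big|.$$

**Proposition 6.1.** For $M\ge3$ and $q<\infty$, $\|\mathcal T\|_q\lesssim_qV(M)$.

We may assume $M$ is large. It suffices to show that $\Pr(\mathcal T>CV(M))\le1/2$ for all such functions and trees. Indeed, stop at the first $k$ at which the supremum over $\xi$ exceeds $CV(M)$. This is decided at dyadic level $k+1$, and each term is bounded. Restarting on the subtrees at that level gives exponential tails.

At a point $x$ we have
$$\big|f_\zeta(k)-e((\zeta-\xi)x)f_\xi(k)\big|\le4\pi|\zeta-\xi|2^{-k}.\tag{6.1}$$

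### Three lemmas

Let $X$ be a complex martingale on the tree with $|X|\le2$, possibly started at a stopping time. Its steps $\Delta_i=X(i+1)-X(i)$ have $\mathcal F_i$-measurable modulus. For a predictable set $\mathcal S$ of steps, put
$$\mathcal T_{\mathcal S}(X)=\max_{k<k'}\Big|\sum_{i\in\mathcal S,\ k\le i<k'}r_{i+2}\Delta_i\Big|.$$

**Lemma 6.2.** Fix $t\ge1$, $v>0$ and $0<\varepsilon\le1$. Each of the following holds except with probability $O(e^{-t})$.

1. If $\sum_{i\in\mathcal S}|\Delta_i|^2\le v$, then $\mathcal T_{\mathcal S}(X)\lesssim\sqrt{vt}$.
2. $\mathcal T_{\mathcal S(\varepsilon)}(X)\lesssim\sqrt\varepsilon\,t$, where $\mathcal S(\varepsilon)$ consists of the steps at which $|X|\le\varepsilon$ on the node and on both children.
3. $\sum_i|\Delta_i|^2\lesssim\varepsilon^2t+N_\varepsilon(X)+1$.

*Proof.* Part 1 is the usual exponential supermartingale bound for conditionally symmetric increments.

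For part 2, the convex function $(|z|^2+\varepsilon^2)^{1/2}$ is bounded on $|z|\le2$ and has Hessian $\gtrsim1/\varepsilon$ on $|z|\le\varepsilon$. So every conditional expectation of the remaining part of $\sum_{\mathcal S(\varepsilon)}|\Delta_i|^2$ is $O(\varepsilon)$. Apply (1.1) and part 1.

For part 3, start a period at time $s$. Let $s'$ be the first time at which the node is a leaf or has a child with $|X-X(s)|>2\varepsilon$. In the latter case start the next period at $s'+1$; then $[s,s'+1]$ contains an $\varepsilon$-jump. So there are at most $N_\varepsilon(X)+1$ periods.

By (1.1), the quadratic variation $u$ on $[s,s']$ satisfies $\mathbb E[\exp(u/(C\varepsilon^2)-1)\mid\mathcal F_s]\le1$. Multiply over the periods and apply Markov's inequality. Each step from $s'$ to $s'+1$ adds $O(1)$. ∎

**Lemma 6.3.** Let $0<\varepsilon<1$, $n=\lceil e^{2M}\varepsilon^{-3}\rceil$ and $D_\varepsilon=4ne^{2M}\varepsilon^{-2}$. One can attach to each node a list of at most $n$ frequencies, extending the list of its parent, with the following property. Outside a set of paths of probability at most $4\varepsilon$, if $|f_\zeta|\ge\varepsilon$ at a node $I$, then $\zeta$ is within $D_\varepsilon/|I|$ of the list of $I$.

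*Proof.* Descend the tree. At each node $I$, append violating frequencies $\zeta$ as long as one exists and the list has fewer than $n$ elements.

Work in $L^2(I,dy/|I|)$, and let $E$ be the span of the $\bar e_\xi$ already listed. For each listed $\xi$ put $t_\xi=1/(2|\zeta-\xi|)$. Shorten $I$ at its right end by $\sum t_\xi$, and convolve the indicator of the result with the uniform measures on the sets $\{0,t_\xi\}$. This gives a function $u$ with
$$0\le u\le\mathbf 1_I,\qquad\|1-u\|^2\le n/D_\varepsilon,\qquad u\bar e_\zeta\perp E.$$
So the projection of $\bar e_\zeta$ onto $E$ has norm at most $\varepsilon e^{-M}/2$. Appending $\zeta$ therefore increases the squared norm of the projection of $f$ by at least $\varepsilon^2/4$.

Passing to the children does not decrease the mean of this squared norm, and it never exceeds $e^{2M}$. The expected final length is thus at most $4e^{2M}\varepsilon^{-2}$. The list is full with probability at most $4\varepsilon$. ∎

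Now set
$$\delta=(\log M)^{-1/40},\qquad\eta=\delta^{1/3},\qquad d=\lceil2000M/\eta^2\rceil.$$
Let $\kappa\in(\eta/32,\eta/16]$ be a power of two. Call a node $I$ *irregular* if it contains a leaf longer than $\kappa|I|$, and *regular* otherwise. Summing over the leaves shows that the expected number of irregular nodes on the path is at most $2/\kappa$.

**Lemma 6.4.** One can attach to each node a list of at most $d$ dyadic rationals $\lambda_1,\lambda_2,\dots$, extending the list of its parent, with the following property. Outside a set of paths of probability at most $0.01$, if $I$ is regular and $|f_\zeta|\ge\eta$ at $I$, then $\zeta$ is within $D/|I|$ of a signed sum $\sum a_i\lambda_i$, $a_i\in\{-1,0,1\}$, of the list of $I$. Here $D=Cd^2/\eta$.

*Proof.* For regular $I$, the two end subintervals of length $\kappa|I|$ are nodes. They carry $f$-mass at most $\eta|I|/4$. Choose a smooth $0\le u_I\le\mathbf 1_I$, equal to $1$ on the rest of $I$, with
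$$|u_I^{(j)}|\le\big(Cd/(\eta|I|)\big)^j\qquad(j\le d).$$
Such a function is obtained by convolving an indicator with $d$ narrow bumps.

Descend the tree. At a regular node, while the list has fewer than $d$ elements, append any dyadic rational $\lambda$ that is farther than $D/|I|$ from all current signed sums and satisfies $|\int fu_Ie_\lambda|>\eta|I|/2$. These are open conditions, so the conclusion holds whenever the list is not full.

For each selection $(I,\lambda)$, choose $\theta$ with $\int fu_I\cos(2\pi\lambda y+\theta)>\eta|I|/2$. Form the Riesz product
$$\Pi=\prod_{(I,\lambda)}\Big(1+\frac\eta4u_I\cos(2\pi\lambda y+\theta)\Big).$$
Inserting the factor $(I,\lambda)$ changes the integral by at most $3^d$ terms $\int ue_\zeta$, with coefficients of modulus at most $1$. Here $|\zeta|>D/|I|$, and $u$ is a product of at most $d$ cutoffs of $I$ and its ancestors, supported in $I$.

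If the constant in $D$ is large, $d$ integrations by parts bound each term by $10^{-d}|I|$. Since $\sum_{(I,\lambda)}|I|\le d$, we get $\int\Pi\le2$.

Using $\log(1+t)\ge t-t^2$ for $|t|\le1/2$, and $f\log(\Pi/f)\le\Pi$, we obtain
$$\frac{\eta^2}{16}\sum_{(I,\lambda)}|I|\le\int f\log\Pi\le\int f\log f+\int\Pi\le M+2.$$
So the expected length of the list is at most $d/100$. ∎

### Proof of Proposition 6.1

**The signed sums.** Let $b_i$ be the time at which $\lambda_i$ is chosen in Lemma 6.4. If it is never chosen, let $b_i$ be the time of the leaf and $\lambda_i=0$. Put $\xi(a)=\sum a_i\lambda_i$.

The probability density $(f+2-\mathbb E[f\mid\mathcal F_\infty])/2$ has average $1$ on every node. It dominates $f/2$ and is at most $e^d$. Dilate by a power of two so that the finitely many $\lambda_i$ become integers. Then move the mass of each cell of length $1/Q$ to its left endpoint.

This gives a measure $\nu$ as in Theorem 4.1, and $f/2$ becomes $g\nu$ with $0\le g\le1$. For large $Q$ we have $|f_{\xi(a)}-2X_a|\le\delta$ from time $b(a)$ on. So, with probability at least $0.9$,
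$$\max_{a\in\mathcal A}N_{62\delta}(f_{\xi(a)};[b(a),\infty))\lesssim\delta^{-8}d(\log d)^{-1/4}\le\delta^2d.$$
Apply parts 3 and 1 of Lemma 6.2 with $t=2d$ to each of these $3^d$ martingales. After removing a further set of probability $o(1)$, the transform of every $f_{\xi(a)}$ over every time interval after $b(a)$ is
$$O(\delta d)=O(\eta M).\tag{6.2}$$

**The small-amplitude lists.** Put $\varepsilon_n=2^{-n}\eta$ for $n\ge0$, and take the lists of Lemma 6.3 with $\varepsilon=\varepsilon_{n+1}$. Their lengths, and the numbers $D_{\varepsilon_{n+1}}$, are at most $e^{C(M+n)}$.

Apply Lemma 6.2(2) with $t=C'(M+n)$ to each entry $\xi$, starting at the time it is chosen. Outside a set of probability at most $0.01+4\eta$, all these lists have the property in Lemma 6.3, and
$$\mathcal T_{\mathcal S(6\varepsilon_n)}(f_\xi)\lesssim\sqrt{\varepsilon_n}\,(M+n)\tag{6.3}$$
for every $n$ and every entry of the corresponding list. Outside a further set of probability $0.01$, the path has $O(1/\eta)$ irregular nodes. The total excluded probability is less than $1/2$.

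**An arbitrary frequency.** Fix a remaining point and $\zeta\in\mathbb R$. Let $k_0$ be the first time at which the node is regular and $|f_\zeta|\ge\eta$. For $n\ge1$, let $k_n$ be the first time at which $|f_\zeta|\ge\varepsilon_n$. In either case use the time of the leaf if there is no such time. Then $k_{n+1}\le k_n$, and $f_\zeta$ vanishes before $\min_nk_n$. There are three kinds of steps to consider.

*Steps after $k_0$.* Lemma 6.4 supplies $a$ with $b(a)\le k_0$ and $|\zeta-\xi(a)|\le D2^{k_0}$. Discard the first $O(\log d)$ steps. By (6.1), the remaining transform differs by $O(1)$ from a unimodular multiple of that of $f_{\xi(a)}$. By (6.2), these steps contribute $O(\eta M)$.

*Steps ending at one of the $k_n$.* Apart from $k_0$ and $k_1$, each such time has the form $k_n<k_{n-1}$ with $n\ge2$. The step then has size at most $2\varepsilon_{n-1}$. These steps contribute $O(1)$ in total.

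*Steps within $[k_{n+1},k_n)$.* Here $|f_\zeta|<\varepsilon_n$, except at irregular nodes when $n=0$. Lemma 6.3 supplies an entry $\xi$, chosen by time $k_{n+1}$, with $|\zeta-\xi|\le D_{\varepsilon_{n+1}}2^{k_{n+1}}$.

After $O(M+n)$ steps, the error in (6.1) is at most $\varepsilon_n$ and decays geometrically. From then on, a step with $|f_\zeta|<\varepsilon_n$ at both ends has $|f_\xi|\le2\varepsilon_n$ at both ends. It therefore belongs to $\mathcal S(6\varepsilon_n)$ for $f_\xi$. By (6.3), the whole block contributes $O(\sqrt{\varepsilon_n}(M+n))$, plus $O(1/\eta)$ when $n=0$.

These bounds also hold for initial segments of the blocks. Summing them gives
$$\mathcal T\lesssim\sqrt\eta\,M=V(M).\qquad∎$$

## 7. Proofs of Theorems A and B

### Proof of Theorem A

Let $0\le F\le e^M$ be integrable on $\mathbb R$. Let $h$ and $k$ be supported in $[0,1)$, with values $(1,1,-1,-1)$ and $(1,-1,-1,1)$ on its four quarters. Let $h_I,k_I$ be their $L^2$-normalized copies on $I$.

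For $\rho\in[1,2)$, $\alpha\in[0,\rho2^N)$ and $N\ge1$, put
$$\mathsf T u=\sum_I\langle u,h_I\rangle k_I.$$
The sum is over the intervals $\alpha+\rho2^j[l,l+1)$ with $|j|\le N$ and $l\in\mathbb Z$. On each top interval, $\mathsf T$ is the transform of Section 6.

Let $t_i(x)$ be the first level at which the average of $F$ on the grid interval containing $x$ exceeds $2^{-i}$, or the final level if there is none. On $\{F^*\le1\}$, $t_0$ is the final level. On a top interval where $F$ does not vanish, $t_i=0$ for large $i$.

If $t_{i+1}<t_i$, the interval at level $t_{i+1}$ has average in $(2^{-i-1},2^{-i}]$. For fixed $i$ these intervals are disjoint, with total length at most $2^{i+1}\|F\|_1$. Apply Proposition 6.1 to $2^iF$ on the trees between $t_{i+1}$ and $t_i$. Since $q\ge2$,
$$\Big\|\sup_\xi|\mathsf T(Fe_\xi)|\Big\|_{L^q(F^*\le1)}\lesssim_q\sum_{i\ge0}2^{-i}V(M+i)(2^i\|F\|_1)^{1/q}\lesssim V(M)\|F\|_1^{1/q}.$$

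Average in $\alpha$, and integrate against $d\rho/\rho$. The resulting operator has multiplier
$$\int_{2^{-N}}^{2^{N+1}}\hat K(t\xi)\,\frac{dt}t,\qquad K(u)=\int k(s+u)h(s)\,ds.$$
The function $K$ is odd, $\int_0^\infty K=-1/8$, and $|\hat K(\xi)|\lesssim\min(|\xi|,|\xi|^{-2})$. So these operators converge strongly on $L^2$ to a nonzero multiple of the Hilbert transform $\mathcal H$. A diagonal subsequence and Fatou's lemma give the same bound for $\sup_{\xi\in\mathbb Z}|\mathcal H(Fe_\xi)|$.

To pass to the circle, split $f$ into four nonnegative parts; so assume $f\ge0$. Take $F=f\mathbf 1_{[-1,2]}$. The Dirichlet kernel is $\sin(2\pi nt)/(\pi t)+O(1)$ for $|t|\le1/2$. Hence, on $[0,1]$,
$$S^*f\lesssim\sup_{\xi\in\mathbb Z}|\mathcal H(Fe_\xi)|+\|f\|_1.$$
Finally, $F^*\le f^*$, and $\|f\|_1\le1$ if $\{f^*\le1\}$ is nonempty. Theorem A follows. ∎

### Proof of Theorem B

Let $|f|\le e^M$ and $\lambda\ge e^{-M}$. Apply Theorem A, with $3M$ in place of $M$, to $V(3M)f/\lambda$. Together with the weak type of $f^*$, this gives
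$$|\{S^*f>\lambda\}|\lesssim V(M)\|f\|_1/\lambda.$$

Now suppose $f=\sum_{j\ge2}f_j$ in $L^1$, with $|f_j|\le\exp(2^j)$. Since $\sum_{j\ge2}j^{-2}<2/3$,
$$|\{S^*f>1\}|\le\sum_j|\{S^*f_j>1\}|+3\sum_j\int_{\{j^{-2}<S^*f_j\le1\}}S^*f_j.$$
The $j$-th terms are $O(V(2^j)\log j\,\|f_j\|_1)$. Since $c<1/240$,
$$|\{S^*f>1\}|\lesssim_c\sum_j2^jj^{-c}\|f_j\|_1.\tag{7.1}$$

*Part 1.* Split $f$ at the heights $\exp(2^j)$ and apply (7.1). This gives the stated inequality. If $\int\Psi(|f|)<\infty$, then, since $\Psi(2t)\lesssim\Psi(t)$, there are trigonometric polynomials $P_j$ with $\int\Psi(|f-P_j|/\lambda)\to0$ for every $\lambda>0$. Thus $S^*(f-P_j)\to0$ in measure, and almost everywhere convergence follows.

*Part 2.* Put $N_j=2^{2^j}$, and let $g_j$ be the de la Vallée Poussin mean of $f$ of order $N_j$. Then $S_ng_j=S_nf$ for $n\le N_j$, and
$$\|g_j\|_1\lesssim\|f\|_1,\qquad\|g_j\|_\infty\lesssim N_j\|f\|_1,\qquad g_j^*\le Cf^*.$$
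Fix $t>0$, and for large $j$ apply Theorem A to $g_j/(Ct)$ with $M=2^j$. By Chebyshev's inequality and Borel–Cantelli, almost everywhere on $\{f^*\le t\}$,
$$\max_{n\le N_j}|S_nf|=O\big(j^{2/q}V(2^j)\big).$$
Choose $q$ with $2/q<1/240-c$, and let $t\to\infty$.

*Part 3.* Put $B_p=(p-1)^{-1}(\log(e+1/(p-1)))^{-c}$. For $t\ge1$ we have $\Psi(t)\lesssim B_pt^p$. Apply part 1 to $f\mathbf 1_{\{|f|>1\}}$, and Carleson's $L^2$ theorem to the rest of $f$. This gives $|\{S^*f>2\}|\lesssim_c B_p\|f\|_p^p$. The claim follows by homogeneity, since $B_p^{1/p}\lesssim B_p$.

*Part 4.* Let $P_j$ be a best $L^1$ approximation to $f$ of degree $N_j$. Jackson's inequality and the hypothesis give
$$\sum_j2^jj^{-c}\|P_j-P_{j-1}\|_1<\infty.$$
For fixed $\lambda>0$ and large $j$, we have $\|P_j-P_{j-1}\|_\infty\le\lambda\exp(2^j)$. Apply (7.1) to $\lambda^{-1}\sum_{j>i}(P_j-P_{j-1})$. It follows that $S^*(f-P_i)\to0$ in measure, so $S_nf\to f$ almost everywhere. ∎

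## References

[A] N. Yu. Antonov, Convergence of Fourier series, *East J. Approx.* 2 (1996), 187–196.

[C] L. Carleson, On convergence and growth of partial sums of Fourier series, *Acta Math.* 116 (1966), 135–157.

[Ch] M.-C. Chang, A polynomial bound in Freiman's theorem, *Duke Math. J.* 113 (2002), 399–419.

[CWW] S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, Some weighted norm inequalities concerning the Schrödinger operators, *Comment. Math. Helv.* 60 (1985), 217–246.

[D] F. Di Plinio, Weak-$L^p$ bounds for the Carleson and Walsh–Carleson operators, *C. R. Math.* 352 (2014), 327–331.

[DF] F. Di Plinio and A. Fragkos, The weak-type Carleson theorem via wave packet estimates, arXiv:2204.08051.

[G] M. R. Gabdullin, Further results on everywhere divergent Fourier series, arXiv:2612.06220.

[Ga] A. M. Garsia, *Martingale Inequalities*, Benjamin, 1973.

[Ha] G. H. Hardy, On the summability of Fourier's series, *Proc. London Math. Soc.* (2) 12 (1913), 365–372.

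[Hu] R. A. Hunt, On the convergence of Fourier series, in *Orthogonal Expansions and their Continuous Analogues*, Southern Illinois Univ. Press, 1968, 235–255.

[K1] S. V. Konyagin, On everywhere divergence of trigonometric Fourier series, *Sb. Math.* 191 (2000), 97–120.

[K2] S. V. Konyagin, Almost everywhere convergence and divergence of Fourier series, *Proc. ICM 2006*, Vol. II, 1393–1403.

[L] D. R. Lewis, Finite dimensional subspaces of $L_p$, *Studia Math.* 63 (1978), 207–212.

[M] D. I. Masyutin, On the relationship between two classical problems concerning the almost-everywhere behavior of Fourier sums, arXiv:2611.36427.

[O] OpenAI, Almost-everywhere Fourier convergence in $L\log L$, preprint, September 2026, github.com/openai/math.

[P] S. Petermichl, Dyadic shifts and a logarithmic estimate for Hankel operators with matrix symbol, *C. R. Acad. Sci. Paris* 330 (2000), 455–460.

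[W] J. Watrous, *The Theory of Quantum Information*, Cambridge Univ. Press, 2018.
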